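\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\vk{\varkappa}
\newcommand\vr{\varrho}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\jp}[1]{[\![#1]\!]}
\newcommand{\br}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Soliton resolution for a two-dimensional ideal fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution, ahead of the fastest linear wave, for all small solutions of the barotropic quasi-geostrophic equation in a half-plane with a coastal shelf. The data need only have small impulse. The convergence holds for all large times and the number of solitary waves is unrestricted. The same is proved for a layer of constant vorticity in the incompressible Euler equations, provided the outer fluid stays away from the wall. The main tool is an exact monotonicity formula, which we obtain by deforming a virial identity of the Benjamin--Ono equation.
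\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behavior of an ideal fluid in the half-plane $y>0$, governed by
\begin{equation}\tag{QG}\label{QG}
q_t+\bigl(\gamma(1-y)_++\psi_y\bigr)q_x-\psi_xq_y=0,\quad -\Delta\psi=\zeta:=q-1_{\{y<1\}},\quad\psi|_{y=0}=0.
\end{equation}
For $\gamma=1$, these are the Euler equations. Then $q$ is the vorticity, and $\zeta\equiv0$ is a layer of constant vorticity on a wall \cite{Pullin,SP}. For $0\le\gamma<1$, this is the barotropic quasi-geostrophic equation. Then $q$ is the potential vorticity of a rotating fluid over a shelf of height $1-\gamma$; see \cite{CJ,HJH} for models of this kind. When $\gamma=0$, the undisturbed fluid is at rest. No integrable structure is known for \eqref{QG}.

The impulse and energy are
\[
P=\int(y-1)\zeta\,dx\,dy\quad\text{and}\quad E=\tfrac12\int\bigl[\psi-\gamma(1-y)_+^2\bigr]\zeta\,dx\,dy.
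\]
By a \emph{state} we mean a function $\zeta$ with $0\le q\le1$ and $P<\infty$; note that $(y-1)\zeta\ge0$. This covers vortex patches of any shape, as well as smooth vorticities. A \emph{solution} is a weakly continuous family of states, with $P$ locally bounded, that satisfies \eqref{QG} in the weak sense. The velocity is bounded and log-Lipschitz, and global solutions are constructed as in \cite{Yud}. Our results apply to every solution.

Linear waves on the interface $y=1$ have group velocity $e^{-2|k|}\le1$. Long waves of elevation are described, in the frame of speed one, by the Benjamin--Ono equation
\begin{equation}\tag{BO}\label{BO}
u_t=\partial_x\bigl(|D|u-u^2\bigr),
\end{equation}
whose soliton of unit speed is $Q(x)=2/(1+x^2)$. Correspondingly, for $c=1+\eps$ slightly above one, \eqref{QG} has a solitary wave $\zeta_c(x-ct,y)$, in which $q$ is the indicator of $\{y<1+\eta_c\}$ and $\eta_c(x)\approx2\eps Q(\eps x)$. See Proposition~\ref{P:sol}. Our main result says that nothing else outruns the linear waves.

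\begin{theorem}\label{T:main}
Fix $0\le\gamma<1$. There is $\delta>0$ so that for every solution of \eqref{QG} with $P\le\delta$ there are $N\in\{0,1,\ldots,\infty\}$, speeds $c_1\ge c_2\ge\cdots>1$, and continuous functions $x_j(t)$, $j\le N$, with
\[
x_j(t)/t\to c_j\quad\text{and}\quad x_j(t)-x_{j+1}(t)\to\infty\quad\text{as }t\to\infty,
\]
such that for every $c>1$ distinct from all $c_j$,
\begin{equation}\label{res}
\lim_{t\to\infty}\int_{x>ct}|y-1|\,\Bigl|\zeta(t,x,y)-\sum_{c_j>c}\zeta_{c_j}(x-x_j(t),y)\Bigr|\,dx\,dy=0.
\end{equation}
The sum is finite, and the corresponding difference of velocity fields tends to zero uniformly on $\{x>ct\}$. Moreover,
\begin{equation}\label{sums}
\sum_jP(\zeta_{c_j})\le P(\zeta)\quad\text{and}\quad\sum_j(E-P)(\zeta_{c_j})\ge(E-P)(\zeta).
\end{equation}
\end{theorem}

\begin{theorem}[Euler equations]\label{T:Euler}
Let $\gamma=1$ and $0<y_0\le\frac12$. There is $\delta>0$ so that the conclusions of Theorem~\ref{T:main} hold for every solution with $P\le\delta$ that satisfies $q=1$ on $\{y<y_0\}$ for all $t\ge0$.
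\end{theorem}

As $P(\zeta_c)\approx4\pi(c-1)$, small impulse does not limit the number of solitary waves. In the long-wave scaling, these are statements about large data. From \eqref{sums} we will also deduce the following.

\begin{corollary}\label{C:stab}
In the setting of either theorem, at least one solitary wave emerges if $E>P$. Moreover, solitary waves with $P(\zeta_c)<\delta$ are asymptotically stable: if $\int|y-1||\zeta(0)-\zeta_c|\to0$, then $c_1\to c$ and $\sum_{j\ge2}P(\zeta_{c_j})\to0$.
\end{corollary}

We make no claim about the region $x\le t+o(t)$, which contains the radiation and any filaments or slow vortices. The extra hypothesis in Theorem~\ref{T:Euler} is an assumption on the solution, which we do not derive from the data. It is there because for $\gamma=1$ the fluid at the wall moves with speed one. A solitary wave then carries an eddy along the wall, in which outer fluid could be trapped.

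\subsection{Prior work on soliton resolution}
The emergence of solitary waves from general disturbances has motivated the study of \eqref{BO} since the work of Ono \cite{Ono}. For \eqref{BO} itself, much is now known. Killip, Laurens, and Vi\c san \cite{KLV} proved sharp well-posedness on the line. Gassot, G\'erard, and Miller \cite{GGM} proved soliton resolution for regular decaying data. See \cite{GG} for infinitely many solitons and \cite{PT} for rough data; the latter also describes a result of Badreddine, Killip, and Vi\c san on convergence along each ray for all $L^2$ data. These works rely on the Lax pair and on G\'erard's explicit formula. Approximation theorems such as \cite{IRTW} transfer information from \eqref{BO} to a fluid only for a finite time.

Without integrability, resolution is known for radial energy-critical waves and equivariant wave maps \cite{DKM,JL}. For equations of Korteweg--de Vries type, the monotonicity and rigidity method of Martel and Merle \cite{MM} describes solutions that start near solitons; for \eqref{BO}, see \cite{KM}. For fluid models, there are results on linear \cite{PS} and conditional \cite{BCM} asymptotic stability of one solitary wave.

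For the Euler equations, asymptotic stability of shear flows is proved in \cite{BM,GL}, in regimes without solitary waves. Solitary waves with piecewise constant vorticity in a channel are constructed in \cite{MSW}. The decomposition of half-plane flows into soliton-like pieces is studied in \cite{ILN} at the level of self-similar weak limits, and \cite{AJY} proves orbital stability for trains of Lamb dipoles. We know of no earlier proof of soliton resolution for a whole neighborhood of an equilibrium of an ideal fluid.

\subsection{The virial identity}
Our starting point is the observation in \cite[\S4.3 and Theorem~6.5]{KLV} that the master symmetry of Fokas and Fuchssteiner \cite{FF} is generated by the center of energy. Like the center of momentum, this moves at constant speed under \eqref{BO}. Combining the two gives
\begin{equation}\label{virial}
\frac{d}{dt}\int(x-t)\bigl[\tfrac12u|D|u-\tfrac13u^3+\tfrac14u^2\bigr]dx=-2\bigl\|(\mc L+\tfrac12)C_+u\bigr\|_{L^2}^2,
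\end{equation}
where $C_+$ is the Szeg\H o projection and $\mc L=-i\partial-C_+u$ is the Lax operator. The right side vanishes only on $0$ and the translates of $Q$. The left side involves only energy and momentum, so it has an exact counterpart for \eqref{QG}. The idea of comparing these two centers goes back to Tao's work on defocusing equations \cite{Tao}.

\subsection{The monotonicity formula}
A perturbation of \eqref{virial} has an error that is linear in the distance to a soliton, and so has no sign. We remove this error by subtracting from the functional its first Taylor polynomial at each solitary wave present. The result, Theorem~\ref{T:mono}, is a bounded quantity that decreases along every ray $x=ct$ with $c>1$ close to one. There is no remainder term.

Section~\ref{S:BO} uses the Lax operator to prove coercivity of \eqref{virial}, uniformly in the number of solitons. This is why one $\delta$ serves for all $c>1$. Section~\ref{S:sol} constructs the solitary waves, Section~\ref{S:mono} proves the monotonicity formula, and Section~\ref{S:res} deduces the theorems.

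\section{Notation and preliminaries}

We prove both theorems at once by replacing $\gamma(1-y)_+$ with
\[
b(y)=\min\{\gamma(1-y)_+,\gamma_*\},\qquad\tfrac12\le\gamma_*<1.
\]
This does not alter the solution if $\gamma_*=\max\{\gamma,\frac12\}$ in Theorem~\ref{T:main}, or $\gamma_*=1-y_0$ in Theorem~\ref{T:Euler}. Constants may depend on $\gamma_*$, and $\kappa$ denotes small positive constants. Throughout, $\eps_0$ is small and
\[
c=1+\eps,\qquad0<\eps\le\eps_0,\qquad P\le\eps_0.
\]

We write $z=(x,y)$, $z'=(x',y')$, $h=x-x'$, and $\jp F=F(x)-F(x')$. The norm of $L^2(\R)$ is $\|\cdot\|$, and $\|F\|_w=\|\sqrt wF\|$. An exponent $\alpha\pm$ may be taken arbitrarily close to $\alpha$. We set $p(x)=\int(y-1)\zeta\,dy$ and
\[
\mathsf f(u)=u^2+(1-\gamma)\min\{u,0\}^2,\qquad\mathsf F(u)=\textstyle\int_0^u\mathsf f.
\]

\subsection{The Green function}
We have $\psi=G\zeta$, where $G=\frac1{4\pi}\log(1+4yy'|z-z'|^{-2})$. With $\omega(h)=\log(1+h^{-2})$,
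\begin{equation}\label{G}
|hG_x|\le2G\lesssim\br y\br{y'}\omega(h),\quad|\nabla_zG|\lesssim\frac{\min\{1,\br{y'}/\br h\}}{|z-z'|},\quad\int G\,dx'=\min\{y,y'\}.
\end{equation}
Let $G_1=\partial_x(hG)$ and $G_2=\frac12(G+G_1)$. Then $\int G_1\,dx'=0$, and for $y,y'\le2$,
\begin{equation}\label{G2}
|G_2|\lesssim\omega(h)\br h^{-2},\qquad|\nabla_{y,y'}G|+|\nabla_{y,y'}G_1|\lesssim|h|^{-1}\br h^{-1}.
\end{equation}
At $y=y'=1$, the kernels $G$ and $G_1$ define the Fourier multipliers
\[
K=\int_0^1e^{-2s|D|}\,ds\quad\text{and}\quad M_1=|D|J,\quad\text{where}\quad J=\int_0^12se^{-2s|D|}\,ds.
\]
We put $M=1-K$ and $B=KM_1/M$. As symbols, $M\simeq\min\{|k|,1\}$ and $0\le M_1\le M$, so $0\le B\le1$. Each of $1-J$, $1-B$, and $1-M_1/M$ is $O(M)$.

A bounded function $\sigma$ has \emph{thickness} $n(x)$ if $\int|\sigma|\,dy\lesssim n$ and $\int\br y|\sigma|\,dy\lesssim n+n^2$. A state has thickness $\sqrt p$.

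\begin{lemma}\label{L:thick}
If $\sigma$ has thickness $n$ and $\|n\|\lesssim1$, then for $2<m<\infty$,
\[
G|\sigma|\lesssim\br y\bigl(\omega*n+\br\cdot^{-2}*n^2\bigr),\quad\|\nabla G\sigma\|_\infty\lesssim\|n\|^{2/3},\quad\bigl\|\sup_y|\nabla G\sigma|\bigr\|_{L^m}\lesssim\|n\|^{2/m}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{G} and from $G\lesssim\br y\omega$ for $|h|\le1$. For the second, the regions $|z-z'|\le s$ and $|z-z'|>s$ contribute $O(s)$ and $O(\|n\|s^{-1/2})$. For the third, use $\int|\sigma||z-z'|^{-1}dy'\lesssim(n/|h|)^{2/m}$ when $|h|\le1$, and then Young's inequality.
\end{proof}

\subsection{Weights}
We use either $a(x)=x$ or the bounded function
\begin{equation}\label{a}
a(x)=\int_{-\infty}^x\br{s/R}^{-5/4}ds,\qquad R\gg1/\eps.
\end{equation}
In both cases $w=a'$ and $\bar w=\jp a/h$. For every interval $I$,
\begin{equation}\label{W}
|w'|\lesssim w/R,\qquad w(x')\lesssim\br{h/R}^{5/4}w(x),\qquad\tfrac1{|I|}\textstyle\int_Iw\lesssim\br{|I|/R}^{1/4}\min_Iw.
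\end{equation}
Let $o_R(1)$ denote quantities that vanish as $R\to\infty$, uniformly for $\eps$ bounded away from zero. Summing \eqref{W} over dyadic $|h|$ gives
\[
\int\frac{|\jp w|+|\bar w-w(x)|}{|h|\br h}\,dx'=o_R(1)w(x).
\]
By Schur's test and Lemma~\ref{L:thick}, we may therefore \emph{freeze the weight}: in a bilinear form with kernel $O(G)$, replacing $w(x')$ or $\bar w$ by $w(x)$ costs $o_R(1)\|n_1\|_w\|n_2\|_w$ for arguments of thickness $n_1,n_2$ supported in $y\le2$. In general, it costs $o_R(1)(\|n_1\|_w^2+\|n_2\|_w^2)$.

\subsection{Local conservation laws}
We work in the frame of speed $c$. There the velocity is $V=(\Psi_y,-\Psi_x)$, where
\[
\Psi=\psi-\phi\quad\text{and}\quad\phi(y)=\textstyle\int_1^y(c-b).
\]
By Lemma~\ref{L:thick}, $\Psi_y\le-\frac12(1-\gamma_*)$. Thus $\{\Psi=0\}$ is a graph $y=1+\eta(x)$, with $|\eta|\lesssim|\psi(x,1)|$ and $\|\eta'\|_\infty\lesssim\|\psi_x\|_\infty$. This streamline serves as a substitute for the interface, which need not be a graph. For a function $\xi(x)$, let $\zeta^\xi=1_{\{y<1+\xi\}}-1_{\{y<1\}}$. We define
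\[
\vr=\zeta-\zeta^\eta,\qquad v=-\int\vr\Psi_y\,dy,\qquad\nu^2=2\int\vr\Psi\Psi_y\,dy.
\]
Since $\vr\Psi\le0$, we have $\nu^2\simeq\int|y-1-\eta||\vr|\,dy$, and $\vr$ has thickness $\nu$. Using $\Psi$ as the variable of integration shows $|v|\le\nu$. Also, $p\lesssim\nu^2+\eta^2$ and $\|\nu\|^2+\|\eta\|^2\lesssim P$. The following expressions are polynomials in $\zeta$:
\begin{equation}\label{poly}
\begin{gathered}
v=-\int\zeta\Psi_y\,dy-\psi(x,1),\qquad\nu^2=2\int\zeta\Psi\Psi_y\,dy+\psi(x,1)^2,\\
\frac d{dt}\int\varphi\zeta=\int\vr\,V\cdot\nabla\varphi=\int\zeta\,V\cdot\nabla\varphi+\int(\psi\varphi_x)(x,1)\,dx.
\end{gathered}
\end{equation}

Let $P_a=\int a(y-1)\zeta$ and $S_a=\int a(\phi-\frac12\psi)\zeta$. The latter localizes $S=cP-E$.

\begin{lemma}\label{L:cons}
For smooth bounded $a$ with $a'$ bounded,
\begin{align}
-\dot S_a&=\tfrac12\int w\nu^2-\tfrac12\int\vr\,V\cdot\nabla[a,G]\zeta,\label{Sdot}\\
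\dot P_a&=\int w(y-1)\zeta\Psi_y-\tfrac12\iint\jp aG_x\,\zeta\zeta\label{Pdot0}\\
&=\mc I(\zeta)-\int w\eta v+O\Bigl(\int|w|\nu^2\Bigr),\label{Pdot}
\end{align}
where $\mc I(\zeta)=-\int w\zeta\Psi-\frac12\iint\jp aG_x\,\zeta\zeta$. In particular, $P$ and $E$ are conserved.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:thick} and truncation, we may assume $a$ has compact support. The gradient of $S_a$ is $-a\Psi+\frac12[a,G]\zeta$, and $V\cdot\nabla\Psi=0$. So \eqref{poly} gives \eqref{Sdot}. It also gives \eqref{Pdot0}, because $G_x$ is antisymmetric; this step needs no smallness. Next,
\[
\dot P_a=\int w\vr(y-1)\Psi_y-\int a\vr\psi_x.
\]
The first term is $-\int w\eta v+O(\int|w|\nu^2)$. As $\Psi=0$ on the graph of $\eta$, we have $\int a\zeta^\eta\psi_x=-\int w\zeta^\eta\Psi$. Hence $-\int a\vr\psi_x=\mc I(\zeta)+\int w\vr\Psi$.
\end{proof}

The right sides converge also when $a=x$, and we take them as definitions in that case. The next lemma collapses $\vr$ onto the line $y=1$.

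\begin{lemma}\label{L:collapse}
Suppose $\eps+\|\nabla\psi\|_\infty\le\vk\ll1$, and let $\nu_*=\sup_{|I|=1}\|\nu\|_{L^2(I)}$. Then
\begin{align*}
\|(G\vr)(\cdot,1+\eta)-Kv\|_w&\lesssim(\vk^{1-}+\nu_*/\vk)\|\nu\|_w,\\
\Bigl|\int w\vr\Psi_y\,G_1\vr+\int wv\,M_1v\Bigr|&\lesssim(\vk^{1-}+\nu_*/\vk)\|\nu\|_w^2.
\end{align*}
\end{lemma}

\begin{proof}
Call $|y-1|\le C\vk$ the \emph{near zone}, with $C$ chosen so that $|\eta|\le C\vk/2$. There $\Psi_y=-1+O(\vk)$. Also, $G$ and $G_1$ differ from their values at $y=y'=1$ by
\[
O(\omega_\vk),\qquad\omega_\vk(h):=\min\{\omega(h),\vk|h|^{-1}\br h^{-1}\}.
\]
Convolution with $\omega_\vk$ has norm $O(\vk^{1-})$ on $L^2_w$. The rest of $\vr$ satisfies $m:=\int\br y|\vr|\,dy\lesssim\nu^2/\vk$. Its contribution to the first estimate is controlled by $\|\omega*m\|_w^2\lesssim\vk^{-1}\nu_*^2\int wm$. By Lemma~\ref{L:thick} and \eqref{W}, its contribution to the second is $O(\nu_*\int wm)$.
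\end{proof}

Since $\|F-F(\cdot-h)\|\lesssim\min\{\br h\|MF\|,\|F\|\}$, we also have
\begin{equation}\label{diff}
\Bigl\|\int\omega_\vk|\jp F|\,dx'\Bigr\|\lesssim\vk^{1-}\bigl(\|MF\|\log\tfrac1s+s\|F\|\bigr)\quad\text{for }0<s<\tfrac12.
\end{equation}

\subsection{Graphs}
For a small Lipschitz function $\xi\in L^2$, let
\[
\mc T(\xi)=\phi(1+\xi)-(G\zeta^\xi)(\cdot,1+\xi).
\]
This is the value of $v$ for the state $\zeta^\xi$. For a general state, the definition of $\eta$ says
\begin{equation}\label{Teta}
\mc T(\eta)=(G\vr)(\cdot,1+\eta).
\end{equation}
Splitting the $y'$ integral at $1+\xi(x)$ and using \eqref{G}, we find
\begin{gather}
\mc T(\xi)=(\eps+M)\xi-\tfrac12\mathsf f(\xi)+\mc E(\xi),\label{T}\\
\mc E(\xi)=\frac1{4\pi}\int\!\!\int_0^1\Bigl[\log\frac{h^2+(2+2\xi(x)-\theta\jp\xi)^2}{h^2+4}-\log\Bigl(1+\frac{\theta^2\jp\xi^2}{h^2}\Bigr)\Bigr]\jp\xi\,d\theta\,dx'.\notag
\end{gather}

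\begin{lemma}\label{L:E}
We have $\|\mc E(\xi)\|\lesssim(\|\xi\|_\infty+\|\xi'\|_\infty^2)\|M\xi\|$.
\end{lemma}

\begin{proof}
The derivative of $\log(h^2+s^2)$ in $s$ is a multiple of the Poisson kernel. Hence
\[
|\mc E(\xi)|\lesssim\|\xi\|_\infty\sup_{1\le s\le3}|(1-e^{-s|D|})\xi|+\int\frac{\jp\xi^2}{\br h^2}\,dx'+\|\xi'\|_\infty^2\int_{|h|\le1}|\jp\xi|\,dx'.
\]
The first term is handled by Sobolev embedding in $s$, and the last is immediate. Splitting $\xi=J\xi+(\xi-J\xi)$ bounds the middle term by $\|\xi\|_\infty$ times the Hardy--Littlewood maximal function of $|(J\xi)'|+|\xi-J\xi|$.
\end{proof}

\section{The Lax operator and coercivity}\label{S:BO}

For real $u\in H^1(\R)$, let $T(u)=|D|u+u-\mathsf f(u)$ and
\begin{equation}\label{D}
\mc D_\gamma(u)=\tfrac12\|T(u)\|^2+\tfrac12\br{T(u),|D|u-u}+\int\tfrac14u^2-\tfrac12\mathsf F(u)\,dx.
\end{equation}
The quantities $\br{C_+u,\mc L^jC_+u}$, $j=0,1,2$, are the momentum, the energy, and the next conserved quantity of \eqref{BO}; see \cite[\S1]{KLV}. Thus
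\begin{align*}
\mc D_1(u)&=\int(u')^2-\tfrac32u^2|D|u+\tfrac12u^4+u|D|u-\tfrac23u^3+\tfrac14u^2\,dx\\
&=2\|(\mc L+\tfrac12)C_+u\|^2.
\end{align*}
It is essential that the constants in the next result do not depend on $\|u\|$.

\begin{proposition}\label{P:BO}
For $0\le\gamma\le1$,
\begin{equation}\label{BOineq}
\|T(u)\|^2\lesssim\mc D_\gamma(u),\qquad\|u\|_{L^4}^4\lesssim\mc D_\gamma(u)+\|u\|^2,\qquad\|u\|_\infty^3\lesssim1+\mc D_\gamma(u).
\end{equation}
If $\mc D_\gamma(u_n)\to0$, then a subsequence converges locally uniformly to $0$ or to a translate of $Q$.
\end{proposition}

\begin{proof}
As $\min\{u,0\}^2$ is a nonincreasing function of $u$, its inner product with $|D|u$ is nonpositive. Expanding \eqref{D} then gives $\mc D_\gamma\ge\mc D_1+(1-\gamma)\int\min\{u,0\}^4$. So we may take $\gamma=1$. Set
\[
f=C_+u,\quad g=C_+|f|^2,\quad k=g-\tfrac12f,\quad W=(\mc L+\tfrac12)f,\quad Z=C_+(\bar fW-f\overline W).
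\]
Then $W=-if'+\frac12f-f^2-g$ and $C_+T(u)=W-k$. Since $|f|^2=g+\bar g$, we also have $Z=-ig'-fg$; this is a case of \cite[Lemma~3.3]{KLV}. The holomorphic extensions to the upper half-plane therefore satisfy
\begin{equation}\label{ODE}
f_y=\tfrac12f-f^2-g-W,\qquad g_y=-fg-Z,\qquad k_y=(\tfrac12-f)k+\tfrac12W-Z.
\end{equation}

Now $2\operatorname{Re}g$ is the Poisson integral of $|f|^2$. Consequently, $|f|^2\le2\operatorname{Re}g$, $|f_y|\lesssim|g|^{1/2}/y$, $|g_y|\le|g|/y$, and $y\operatorname{Re}g$ increases with $y$. The second equation in \eqref{ODE} gives $|f|\le y^{-1}+|Z|/|g|$. Inserting this into the first yields
\begin{equation}\label{gbound}
|g|\lesssim y^{-1}+y^{-2}+|W|+|Z|^{1/2}+|Z|^{2/3}.
\end{equation}

Let $W^*(x)$ and $Z^*(x)$ be the suprema of $|W|$ and $|Z|$ on the vertical line above $x$, and put $\Lambda=1+(W^*)^{1/2}+(Z^*)^{1/3}$. Then $|g|\lesssim\Lambda^2$ for $y\ge1/\Lambda$. For smaller $y$, the monotonicity of $y\operatorname{Re}g$ gives $|f|^2\lesssim\Lambda/y$, so $\int_0^{1/\Lambda}|f|\,dy\lesssim1$. Gronwall's inequality in the equation for $g$ now shows
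\[
|f|^2+|g|+|f'|\lesssim\Lambda^2\quad\text{for all }y\ge0.
\]

Let $\Omega=\{W^*+Z^*>\kappa\}$, with $\kappa$ small. If $x\notin\Omega$, then $f$ is bounded on the vertical line, and \eqref{gbound} gives $|f|\le\frac14$ for $y\ge C$. Integrating the equation for $k$ from $y=\infty$, we get $|k(x)|\lesssim W^*+Z^*$. On $\Omega$ we use the bound by $\Lambda^2$. Together, these give
\[
\|k\|^2+\int_\Omega|f|^4+|f'|^2\lesssim Y:=\int(W^*)^2+\min\{(Z^*)^2,(Z^*)^{4/3}\}<\infty.
\]
In the definition of $Z$, split $f=f1_{\Omega^c}+f1_\Omega$. The Riesz and maximal theorems in $L^2$ and $L^{4/3}$ give $Y\lesssim\|W\|^2+\|W\|^{4/3}Y^{1/3}$. Thus $Y\lesssim\mc D_1(u)$. Since $u$ is bounded off $\Omega$, all of \eqref{BOineq} follows.

If $\mc D_1(u_n)\to0$, then $f_n$ is bounded in $H^1$ on unit intervals, uniformly. Hence $Z_n\to0$ in $L^2$. A subsequential limit solves \eqref{ODE} with $W=Z=0$, and by \eqref{gbound} it vanishes as $y\to\infty$. This forces $k=0$, and so $f_y=-f^2$. Thus $f=0$ or $f=i/(z-z_0)$. In the second case, the boundary relation $2\operatorname{Re}g=|f|^2$ gives $\operatorname{Im}z_0=-1$.
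\end{proof}

We will use the fact that $L=|D|+1-2Q$ has kernel spanned by $Q'$; see \cite{BBSSB}. Its essential spectrum is $[1,\infty)$. Also, $|D|Q=(xQ)'$ and $L(xQ)'=-Q$. Fix a nonzero even $\varphi\in C_c^\infty(\R)$ that is nonincreasing on $[0,\infty)$. Then $\br{\varphi',Q'}>0$.

\begin{corollary}\label{C:Hess}
Suppose the points $x_j$ are sufficiently separated, and $A$, $A_1$ are sufficiently close in $L^\infty$ to $\sum Q(x-x_j)$ and $\sum(x-x_j)Q'(x-x_j)$, respectively. With $L_A=|D|+1-2A$,
\[
\tfrac12\|L_Af\|^2+\tfrac12\br{L_Af,|D|f-f}+\tfrac14\int(1-2A-2A_1)f^2\ge\kappa\|f\|_{H^1}^2-C\sum_j\br{f,\varphi'(\cdot-x_j)}^2.
\]
\end{corollary}

\begin{proof}
For $A=A_1=0$, the left side is $\|(|D|+\frac12)f\|^2$. For $A=Q$ and $A_1=xQ'$, it is the quadratic part of $\mc D_1(Q+f)$. By \eqref{BOineq}, this dominates $\kappa\|Lf\|^2$, which gives the claim.

In general, use a slowly varying partition $\sum\chi_j^2=1$, with one piece around each $x_j$ and one for the complement. The localization error is small because $\sum\|[|D|,\chi_j]f\|^2\lesssim\sup\|\chi_j'\|_\infty^2\|f\|^2$. This follows from Calder\'on's commutator estimate, applied to $\sum\pm\chi_j$ and averaged over signs.
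\end{proof}

\section{Solitary waves}\label{S:sol}

\begin{proposition}\label{P:sol}
There is an even positive solution $\eta_c(x)=2\eps u_\eps(\eps x)$ of $\mc T(\eta_c)=0$, which is $C^1$ in $c$ and satisfies
\begin{equation}\label{ue}
|u_\eps-Q|\lesssim\eps\br x^{-2}\quad\text{and}\quad|(u_\eps-Q)^{(i)}|\lesssim\eps\br x^{-3}\quad\text{for }1\le i\le10.
\end{equation}
The state $\zeta_c:=\zeta^{\eta_c}$ is stationary in the frame of speed $c$, and
\[
\lambda:=S(\zeta_c)/P(\zeta_c)=\tfrac\eps2+O(\eps^2).
\]
Both $P(\zeta_c)$ and $e(c):=E(\zeta_c)/P(\zeta_c)=c-\lambda$ are strictly increasing in $c$.
\end{proposition}

\begin{proof}
As \eqref{ue} implies positivity, we may take $\mathsf f(u)=u^2$. After rescaling, the equation reads
\[
(1+M_\eps)u=u^2-\mc E_\eps(u),\qquad M_\eps=\eps^{-1}M(\eps D).
\]
The two logarithms in \eqref{T} contribute
\[
\mc E_\eps(u)=\int\frac{\eps A_1\jp u}{h^2+4\eps^2}\,dx'+\eps^2\int\frac{A_2\jp u^3}{h^2}\,dx'.
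\]
Here $A_1$ is a smooth function of $(u(x),u(x'))$ that vanishes at the origin and is even in $h$, while $A_2$ is a smooth function of $\jp u/h$.

Fix a large $m$ and work with even functions, in the norm $\|(1+M_\eps)u\|_{H^m}$. This norm times $\min\{1,|h|+\eps\}$ controls $\|u-u(\cdot-h)\|_{H^m}$. So, as a map into $H^m$, $\mc E_\eps$ has $C^2$ norm $O(\eps^{1-})$ on bounded sets. Pairing $h$ with $-h$ shows $\mc E_\eps(Q)=O(\eps)$, and $(M_\eps-|D|)Q=O(\eps)$. Moreover, $(1+M_\eps)^{-1}\to(1+|D|)^{-1}$ in norm, so $1+M_\eps-2Q$ is uniformly invertible. Contraction mapping now gives $u_\eps=Q+O(\eps)$ in $H^m$.

Next we prove decay. The operator $(1+M_\eps)^{-1}=\eps(c-K)^{-1}$ is convolution with a probability measure. Its symbol is even and satisfies uniform symbol bounds on $[0,\infty)$. So for $|x|\ge1$, its kernel is $O(x^{-2})$ and the derivatives of the kernel are $O(|x|^{-3})$. Using $|\jp u|\lesssim\min\{1,|h|\}$ and the smallness of $u_\eps$ outside a fixed interval, we obtain
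\[
|u_\eps|\le C\br x^{-2}+\mc A|u_\eps|,
\]
where $\mc A$ is a positive operator of norm at most $\frac12$ on both $L^\infty$ and $\br x^{-2}L^\infty$. Thus $|u_\eps|\lesssim\br x^{-2}$. By interpolation, derivatives up to order $m/20$ are $O(\br x^{-7/4})$.

Let $\mc S$ be the class of functions that are $O(\br x^{-2})$ and whose derivatives, up to a large order, are $O(\br x^{-3})$. Then $u_\eps^2$ and $\eps^{-1}\mc E_\eps(u_\eps)$ are bounded in $\mc S$. Indeed, on $|h|\lesssim1$ we pair $h$ with $-h$ and use that two decaying factors are present. On $|h|\gtrsim1$, the only other terms are convolutions with kernels bounded in $\mc S$.

The multipliers $(1+M_\eps)^{-1}$, $(1+|D|)^{-1}$, and $\eps^{-1}(|D|-M_\eps)$ preserve $\mc S$, with a fixed loss of derivatives. Hence $u_\eps$ is bounded in $\mc S$, and
\[
(1+|D|)(u_\eps-Q)=(u_\eps+Q)(u_\eps-Q)+O_{\mc S}(\eps).
\]
Using this identity twice gives \eqref{ue}.

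The formula for $\lambda$ follows from $S(\zeta_c)=\int_0^1\br{\mc T(s\eta_c),\eta_c}\,ds$. The implicit function theorem gives $\partial_c\eta_c=-\mc T'(\eta_c)^{-1}\eta_c$. Therefore $\partial_cP(\zeta_c)\to-4\br{Q,L^{-1}Q}=4\pi$ as $\eps\to0$. Finally, $\partial_cE=c\,\partial_cP$, so $e'=\lambda\,\partial_cP/P>0$.
\end{proof}

\section{The monotonicity formula}\label{S:mono}

\subsection{The functional}
Let $\mc F_a=S_a-\lambda P_a$. Our choice of $\lambda$ ensures that $\mc F_1(\zeta_c)=0$. A subscript $j$ on $\zeta$ or $\eta$ will denote the solitary wave centered at a point $x_j$, and $a_j=a(x_j)$, $w_j=w(x_j)$. We define
\[
\ell_j=\tfrac12[a,G]\zeta_j-\lambda(a-a_j)\eta_j,\qquad\mc C_j(\zeta)=\mc F_a(\zeta_j)+\int\ell_j\,(\zeta-\zeta_j).
\]
On the graph of $\eta_j$, the gradient of $\mc F_a$ at $\zeta_j$ equals $\ell_j-\lambda a_j\eta_j$. Since $\int\eta_j\eta_j'=0$, it follows that
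\begin{equation}\label{dC}
\partial_{x_j}\mc C_j=\int(\partial_{x_j}\ell_j)(\zeta-\zeta_j).
\end{equation}

\begin{lemma}\label{L:ell}
Let $\ell$ denote $\ell_j$ for $a=x$ and $x_j=0$. Then
\begin{equation}\label{ell}
\begin{gathered}
|\ell|\lesssim\eps^{1-}(\eps+|y-1|)\br{\eps x}^{-1+},\qquad|\ell_y|\lesssim\eps^{1-}\br{\eps x}^{-1+},\\
|\ell_x|\lesssim\eps^{2-}(\eps+|y-1|)\br{\eps x}^{-2}.
\end{gathered}
\end{equation}
For the weight \eqref{a}, with $s=x-x_j$,
\begin{equation}\label{ellR}
\br s^{3/4}|\ell_j-w_j\ell(s,y)|+\br s^{7/4}|\partial_{x_j}\ell_j+w_j\ell_x(s,y)|\lesssim_\eps R^{-1/4}w_j\br y.
\end{equation}
\end{lemma}

\begin{proof}
If we set $y=y'=1$ in the kernel $hG$, then $\ell_x$ becomes $\frac12M_1\eta_c-\lambda(x\eta_c)'$. By \eqref{ue} and $|D|Q=(xQ)'$, this is $O(\eps^3\br{\eps x}^{-2})$. Integrating gives the corresponding bound for $\ell$.

Now move $y'$, and then $y$, to their true values. Along the way, the vertical derivatives of $hG$ are $O(\br h^{-1})$ and those of $G_1$ are $O(h^{-2})$. In estimating $\ell_x$, we put the $x$ derivative on $\eta_c$ for $|h|\lesssim1/\eps$ and on the kernel otherwise. This gives \eqref{ell}.

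For \eqref{ellR}, note that $\ell_j$ is linear in $a-a_j$, and that $|a-a_j-w_js|\lesssim w_jR^{-1/4}|s|^{5/4}$ by \eqref{W}. Then use \eqref{G} and \eqref{ue}.
\end{proof}

To locate the solitary waves in a state, put
\[
\Theta_{x_0}(s)=\int\varphi\bigl(\eps(x-x_0)-s\bigr)\zeta\,dx\,dy.
\]
Let $\Theta^c$ be this function for $\zeta=\zeta_c$ and $x_0=0$. It is close to $2\varphi*Q$, which has a nondegenerate maximum at the origin. Fix a small absolute constant $\vartheta$. We call $x_j$ a \emph{marked point} if
\[
\Theta_{x_j}'(0)=0\quad\text{and}\quad D_j:=\|\Theta_{x_j}-\Theta^c\|_{H^3(-1,1)}^2<2\vartheta.
\]
Marked points are $\gtrsim1/\eps$ apart, and each has impulse $\gtrsim\eps$ within distance $C/\eps$. So there are $O(P/\eps)$ of them. Let $\chi_j$ be a smooth function of $D_j$, equal to $1$ for $D_j\le\vartheta$ and to $0$ for $D_j\ge\frac32\vartheta$. Since $\partial_t\int\zeta\,dy=v_x$, the implicit function theorem gives
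\begin{equation}\label{mod}
|\dot\chi_j|+\eps|\dot x_j|\lesssim\eps^{1/2}\|\nu\|_{L^2(|x-x_j|\le C/\eps)}.
\end{equation}

Our monotone quantity is
\[
\Sigma(\zeta)=\mc F_a(\zeta)-\sum_j\chi_j\,\mc C_j(\zeta),
\]
with $a$ as in \eqref{a}. We have $\mc C_j=O_\eps(w_j)$, so $\Sigma$ is bounded. It is Lipschitz along solutions, and $-\dot\Sigma$ equals
\begin{equation}\label{Gdef}
\mc G_a(\zeta):=-\dot S_a+\lambda\dot P_a+\sum_j\Bigl[\chi_j\int\vr\,V\cdot\nabla\ell_j+\dot\chi_j\mc C_j+\chi_j\dot x_j\,\partial_{x_j}\mc C_j\Bigr].
\end{equation}
This is a function of the state alone. It also makes sense for $a=x$, in which case $\mc F_a(\zeta_j)=0$.

\begin{theorem}[Monotonicity]\label{T:mono}
If $\eps_0$ is small, then for every $\beta\in(0,\eps_0)$ there is $R$ so that the following hold for all $c\in[1+\beta,1+\eps_0]$ and all states with $P\le\eps_0$:
\begin{enumerate}
\item[(i)] $\mc G_a(\zeta)\ge0$.
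\item[(ii)] If $c_n\to c$ and $\mc G_a(\zeta_n)\to0$, computed with speed $c_n$, then a subsequence of $\zeta_n$ converges weakly to $0$ or to a translate of $\zeta_c$.
\item[(iii)] $\int_{-1}^1p\,dx\lesssim_\beta\mc G_a(\zeta)+\sum_j\br{x_j}^{-4}$, where the sum is over marked points.
\end{enumerate}
\end{theorem}

The proof distinguishes two kinds of states.

\begin{definition}
A state is \emph{$\mu$-tame} if $\|\psi_x\|_\infty\le\mu\eps$, $\|\psi_y\|_\infty\le\mu\eps^{1/2}$, and on every interval $I$ of length $1/(\mu\eps)$,
\[
\textstyle\int_I\nu^2\le\mu\eps^3\quad\text{and}\quad|\eta-\eta_*|\le\mu\eps,
\]
where $\eta_*$ is $0$ or a translate of $\eta_c$, depending on $I$.
\end{definition}

\subsection{States that are not tame}

\begin{proposition}\label{P:wild}
For each $\mu>0$ there is $\theta>0$ so that, if $\eps_0$ is small, every state with $\mc G_x(\zeta)\le\theta\eps^3$ is $\mu$-tame.
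\end{proposition}

\begin{proof}
Here $w=1$. Let $\xi=J\eta$, $A=\eps+\|\eta\|_\infty$, and
\[
X^2=\|\nu\|^2+\|M\eta\|^2+\|\eta\|_{L^4}^4+\eps^2\eps_0.
\]
Then $X$ is small, and $\eps^{3/2}+\eps\|\eta\|\lesssim X$. We have $\|\xi'\|\lesssim X$, so $\|\xi\|_\infty\lesssim X^{2/3}$. Also, $\zeta-\zeta^\xi$ has thickness $\nu+|\eta-\xi|$, whose norm is $O(X)$. The function $\partial_xG\zeta^\xi$ is bounded by the maximal function of $\xi'$. So \eqref{G} and Lemma~\ref{L:thick} give
\begin{equation}\label{amp}
\|\nabla\psi\|_\infty+\|\eta\|_{W^{1,\infty}}\lesssim X^{\frac23-},\qquad\bigl\|\sup_y|\psi_x|\bigr\|_{L^{2+}}\lesssim X^{1-}.
\end{equation}
All errors will be bounded by
\[
\mathrm{Err}=X^{3/2}\|\nu\|+X^{1/20}\|\nu\|^2+(A+X)X^2.
\]

\emph{Step 1.} We claim that
\begin{equation}\label{red}
\mc G_x=\tfrac12\|\nu\|^2+\tfrac12\br{v,M_1(\eta+v)-\eps\eta}+\tfrac\eps4\int\eps\eta^2-\mathsf F(\eta)\,dx+O(\mathrm{Err}).
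\end{equation}
In \eqref{Sdot}, the horizontal velocity contributes $-\frac12\int\vr\Psi_y\,G_1(\vr+\zeta^\eta)$. Lemma~\ref{L:collapse}, with $\vk=X^{3/5}$, handles $G_1\vr$. In the near zone, $\int G_1\,dx'=0$ gives
\[
G_1\zeta^\eta=M_1\eta+O\Bigl(\int\omega_\vk|\jp\eta|\,dx'\Bigr),
\]
and by \eqref{diff} with $s=X$, this error has norm $O(X^{3/2})$. Outside the near zone, the contribution is $O(A\|\nu\|^2/\vk)$.

For the vertical velocity, we have $|\partial_y[x,G]\zeta|\lesssim\br\cdot^{-1}*(|\eta|+\nu+\nu^2)$. This is $O(X^{\frac23-})$ in $L^m$ for large $m$. By \eqref{amp}, the contribution is $O(X^{3/2}\|\nu\|)$.

Next, $\mc I(\zeta)=\int\phi\zeta-\int\zeta\,G_2\zeta$. Since $G_2$ is symmetric in $(y,y')$ and even in $h$,
\[
\mc I(\zeta^\eta)=\tfrac12\int\eps\eta^2-\mathsf F(\eta)\,dx+\tfrac12\iint G_2\,\jp{\zeta^\eta(\cdot,y)}\,\jp{\zeta^\eta(\cdot,y')}.
\]
The last term is $O(\|M\eta\|^2)$ by \eqref{G2}. The gradient $\phi-2G_2\zeta^\eta$ is Lipschitz in $y$, and for the same reason it has norm $O(X)$ on the graph of $\eta$. Hence $\mc I(\zeta)=\mc I(\zeta^\eta)+O(X^2)$. Replacing $\lambda$ by $\eps/2$ costs $O(\eps X^2)$.

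It remains to bound the sum in \eqref{Gdef}. There are $O(\eps_0/\eps)$ marked points, so \eqref{ell} and \eqref{amp} give
\[
\sum_j\int|\vr\,V\cdot\nabla\ell_j|\lesssim\eps^{1-}X^{1-}\|\nu\|.
\]
The map $F\mapsto(\int F\br{\eps(x-x_j)}^{-1+}dx)_j$ has norm $O(\eps^{-\frac12-})$ from $L^2$ to $\ell^2$, by Schur's test on its Gram matrix. It is also bounded from $L^1$ to $\ell^2$. We apply it to
\[
\int(\eps+|y-1|)|\zeta|\,dy\lesssim\eps|\eta|+\eta^2+\eps\nu+\nu^2,
\]
and note that $\int(\eps+|y-1|)\zeta_j\lesssim\eps$. With \eqref{dC} and \eqref{mod}, this bounds the other two terms by $\eps^{1-}X\|\nu\|$. This proves \eqref{red}.

\emph{Step 2.} We compare \eqref{red} with \eqref{D}. Let $F=\frac12\mathsf f(\eta)-\eps\eta$, so that $\|F\|\lesssim X$. Replacing $\eta$ by $\xi$ changes $F$ by $O(AX)$ in $L^2$, and therefore $\|MF\|\lesssim AX$. By \eqref{Teta} and Lemmas~\ref{L:collapse} and~\ref{L:E},
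\begin{equation}\label{rel}
M\eta=Kv+F+\mathsf r,\qquad\|\mathsf r\|\lesssim X^{1/2}\|\nu\|+X^{-3/5}\|\nu\|^2+(A+X)X.
\end{equation}
Applying $M_1/M$, we find that, up to errors of the same size,
\begin{equation}\label{alg}
|D|\xi=M_1\eta=Bv+F\quad\text{and}\quad(|D|+\eps)\xi-\tfrac12\mathsf f(\xi)=Bv.
\end{equation}
Write $\xi(x)=2\eps u(\eps x)$ and $\mc D=4\eps^3\mc D_\gamma(u)$. We insert \eqref{alg} into both \eqref{D} and \eqref{red}. As $\|(1-B)(F-\eps\eta)\|\lesssim AX$, this gives
\[
\mc G_x-\mc D=\tfrac12\|\nu\|^2+\tfrac12\br{v,(B+M_1)v}-\|Bv\|^2+O(\mathrm{Err}).
\]
Since $B^2\le B$ and $M_1\ge0$, we conclude that
\begin{equation}\label{comp}
\mc G_x\ge\mc D+\tfrac12\bigl(\|\nu\|^2-\|Bv\|^2\bigr)-C\,\mathrm{Err}.
\end{equation}
Now $\|Bv\|\le\|\nu\|$, while $\|Bv\|^2\lesssim\mc D+\mathrm{Err}$ by \eqref{BOineq}. Thus
\[
\mc G_x\ge\kappa Y^2-C\,\mathrm{Err},\qquad Y^2:=\mc D+\|\nu\|^2.
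\]

\emph{Step 3.} From \eqref{BOineq} and \eqref{rel}, we get $X^2\lesssim Y^2+\eps^2\eps_0$ and $\|\xi\|_\infty\lesssim\eps+Y^{2/3}$. By \eqref{rel} again, $\|M^2\eta\|\lesssim\|\nu\|+X^{3/2}$.

Split $\eta$ smoothly at frequency one. The low-frequency part is within $O(X)$ of $\xi$ in $L^\infty$, and its derivative is $O(X)$. The high-frequency part is Lipschitz and has $L^2$ norm $O(\|M^2\eta\|)$. By interpolation and Lemma~\ref{L:thick},
\begin{equation}\label{fine}
\|\eta-\xi\|_\infty+\|\psi_x\|_\infty\lesssim X+\|\nu\|^{2/3}.
\end{equation}
In particular, $A\lesssim\eps+Y^{2/3}$. It follows that $\mathrm{Err}\le o(1)(Y^2+\eps^3)$ as $\eps_0\to0$. The hypothesis therefore gives $Y^2\lesssim\theta\eps^3$, and then $X\lesssim\eps\sqrt{\eps_0}$. For small $\theta$, tameness follows from \eqref{amp}, \eqref{fine}, and the last statement of Proposition~\ref{P:BO}, applied to the translates of $u$.
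\end{proof}

\subsection{Tame states}
In this subsection, $a$ is given by \eqref{a} and $\zeta$ is $\mu$-tame. We write $o(1)$ for a quantity that is small when $\mu$ and $\eps_0$ are small and $R$ is then large, depending on a lower bound for $\eps$.

The marked points now lie within $o(1/\eps)$ of the centers of the solitary waves in the definition of tameness, with one point for each wave. Moreover, $\chi_j=1$ and $\dot\chi_j=0$. Let $d_j\le\infty$ be the distance from $x_j$ to the nearest other marked point, so that $1/d_j=o(\eps)$. Let $U_j$ be $\eta_j$ times a smooth cutoff at scale $d_j$, equal to one on $|x-x_j|\le d_j/4$ and supported in $|x-x_j|\le d_j/3$. We define
\begin{gather*}
U=\sum_jU_j,\qquad r=\eta-U,\qquad\Pi=\sum_{j\ne k}\frac{a_j-a_k}{(x_j-x_k)^3},\\
\mc N=\|\nu\|_w^2+\|M(\sqrt wr)\|^2+\eps^2\|r\|_w^2+\eps\Pi.
\end{gather*}
Note that $\|r\|_\infty=o(\eps)$. The sum $\Pi$ has positive terms. It expresses the repulsion between solitary waves.

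\begin{proposition}\label{P:tame}
If $\mu$ and $\eps_0$ are small and $R$ is large, then $\mc G_a(\zeta)\ge\kappa\mc N$.
\end{proposition}

\begin{proof}
Let $g=\sum(a-a_j)U_j'$. By \eqref{W} and \eqref{ue}, $|g|\lesssim\eps w\br{\eps(x-x_j)}^{-7/4}$ on the support of $U_j$, and $|g'|\lesssim\eps^2w$. Every graph $\xi$ used below satisfies $\|\xi\|_\infty\lesssim\eps$ and $\|\xi'\|_\infty=o(\eps)$. Consequently,
\begin{equation}\label{slow}
\int\frac{|\jp\xi|}{|h|\br h}\,dx'=o(\eps)\quad\text{and}\quad\int\frac{|\jp g|}{|h|\br h}\,dx'=o(\eps)w.
\end{equation}
Let $G_\xi$ denote the restriction of $G$ to the graph of $\xi$. By \eqref{T}, the symmetric operator $\mc T'(\xi)$ takes the form
\begin{equation}\label{Tprime}
\begin{gathered}
\mc T'(\xi)f=W_\xi f+\int G_\xi\jp f\,dx',\\
W_\xi=\eps-\tfrac12\mathsf f'(\xi)+o(\eps),\qquad|G_\xi-G_0|\lesssim\eps\br h^{-2}.
\end{gathered}
\end{equation}

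\emph{Step 1: The tails.} Let $\rho_j=d_j+|x-x_j|$ and $\tau=\sum_j\rho_j^{-2}\br{\rho_j/R}^{1/4}$. We claim that
\begin{equation}\label{tails}
\|\tau\|_w^2=o(\eps\Pi),\qquad|\mc T(U)|\lesssim\tau,\qquad\sum_j|a-a_j|\,|\mc T'(U)U_j'|\lesssim w\tau.
\end{equation}
Where $\rho_j\le\sqrt R$, the weight is comparable to $w_j$. We have $\int\rho_j^{-4}\lesssim d_j^{-3}$ and $\int\rho_j^{-2}\rho_k^{-2}=o(\eps)|x_j-x_k|^{-2}$. So these parts of $\tau$ contribute $o(\eps\Pi)$.

For the remaining parts, let $x_k$ be the nearest neighbor of $x_j$. By \eqref{W}, the square of the $j$th summand has weighted integral $O(\rho^{-9/4}\bar w(x_j,x_k))$ over the region $\rho_j\simeq\rho$. Summing over dyadic $\rho\gtrsim\max\{d_j,\sqrt R\}$ gives $O(R^{-1/8}\Pi)$. As there are $O(1/\eps)$ summands, the first claim follows.

By \eqref{Tprime} and the evenness of $G_0$ in $h$,
\begin{equation}\label{ptwise}
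|\mc T'(\xi)f(x)|\lesssim\sum_{i\le2}\eps^{1-i}\sup_{|h|\le1/\eps}|f^{(i)}(x')|+\int_{|h|\ge1/\eps}\frac{|f(x')|}{h^2}\,dx'.
\end{equation}
Let $x_j$ be the marked point nearest to $x$. Applying \eqref{ptwise} to $f=U-\eta_j$ and using $\mc T(\eta_j)=0$ gives the second claim.

For $|x-x_j|\ge d_j/2$, we have $\mc T'(U)U_j'=-\partial_xG\zeta^{U_j}=O(|x-x_j|^{-3})$. For $|x-x_j|\le d_j/2$, we use $\mc T'(\eta_j)\eta_j'=0$ to write
\[
\mc T'(U)U_j'=[\mc T'(U)-\mc T'(\eta_j)]U_j'-\mc T'(\eta_j)(\eta_j-U_j)'.
\]
The second term is $O(d_j^{-3})$ by \eqref{ptwise}. On this interval, $\tau$ is essentially constant, and $|U-\eta_j|+\eps^{-1}|(U-\eta_j)'|\lesssim\tau/\eps$. So the first term is bounded by
\[
\eps^{-1}\tau\bigl(|U_j'|+\br\cdot^{-2}*|U_j'|\bigr)\lesssim\eps\tau\br{\eps(x-x_j)}^{-2}.
\]
Together with \eqref{W}, these bounds give the third claim.

\emph{Step 2: Modulation.} We have $|\eta-\eta_j|\lesssim|r|+\tau/\eps+\sum_{k\ne j}U_k$. So \eqref{dC}, \eqref{mod}, Lemma~\ref{L:ell}, and Cauchy--Schwarz give
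\[
\sum_j|\dot x_j\,\partial_{x_j}\mc C_j|\lesssim\eps^{1-}\mc N+o_R(1)\Bigl(\mc N+\sum_jw_jd_j^{-7/2}\Bigr)=o(\mc N).
\]
Here we used $w_jd_j^{-3}\lesssim\Pi$. Also, $\sum((a-a_j)\eta_j)'=wU+g+O(w\tau/\eps)$. Hence
\begin{equation}\label{Gsplit}
\mc G_a=\tfrac12\|\nu\|_w^2-\tfrac12\int\vr\,V\cdot\nabla[a,G]\tilde\zeta-\lambda\int wrv+\lambda\mc R(\zeta)+o(\mc N),
\end{equation}
where
\[
\tilde\zeta=\vr+(\zeta^\eta-\zeta^U)-\sum_j(\zeta^{\eta_j}-\zeta^{U_j})\quad\text{and}\quad\mc R(\zeta)=\mc I(\zeta)+\int gv.
\]

\emph{Step 3: The commutator term.} We claim that
\begin{equation}\label{comm}
-\int\vr\,V\cdot\nabla[a,G]\tilde\zeta=\int wv\,M_1(r+v)+o(\mc N).
\end{equation}
For the horizontal velocity, we freeze the weight, so that the kernel becomes $wG_1$. The source $\vr$ is covered by Lemma~\ref{L:collapse} with $\vk=\eps^{1/2}$. The other sources have thickness $O(\eps)$, so outside the near zone they contribute $O(\eps\|\nu\|_w^2/\vk)$. In the near zone,
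\[
G_1(\zeta^\eta-\zeta^U)=\int_0^1\!\!\int G_1\bigl(z;x',1+(U+\theta r)(x')\bigr)\bigl(r(x)-\jp r\bigr)\,dx'\,d\theta.
\]
The coefficient of $r(x)$ is $o(\eps)$, by \eqref{G2}, \eqref{slow}, and $\int G_1\,dx'=0$. The rest is $M_1r+O(\int\omega_\vk|\jp r|)$, and \eqref{diff} with $s=\eps$ controls this error. The same computation, with \eqref{ptwise} for $M_1$, shows that the last source produces $O(\tau)$.

The vertical velocity is $-\psi_x=o(\eps)$, and here the kernel is $\bar w\,hG_y$. For $y,y'\le2$,
\[
hG_y=\frac{y'}\pi\frac h{1+h^2}+O(\br h^{-2}).
\]
The thickness of $\tilde\zeta$ has $L^2_w$ norm $O(\sqrt{\mc N}/\eps)$. On $|h|\le\sqrt R$, we have $\bar w=\sqrt{w(x)w(x')}\,(1+O(h/R))$. So the $L^2$ bound for truncated Hilbert transforms shows that this region contributes $o(\mc N)$.

On $|h|\ge\sqrt R$, the kernel is $O(\sqrt{w(x)w(x')}\,|h|^{-3/4})$. Convolution with this tail has norm $o_R(1)$ from $L^2$ to $L^6$, and $\sup_y|\psi_x|$ is bounded in $L^3$. Finally, the part of $\vr$ in $y\ge2$ satisfies $\int y|\vr|\,dy\lesssim\nu^2$. By Cauchy--Schwarz and \eqref{W}, the terms involving it are $O(\eps\|\nu\|_w^2)$. This proves \eqref{comm}.

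\emph{Step 4: The impulse term.} We claim that
\begin{equation}\label{R}
\mc R(\zeta)\ge\kappa\Pi+\tfrac12\int\bigl[w(\eps-U)-g\bigr]r^2-o(\mc N/\eps).
\end{equation}
For the state $\zeta^\xi$, we have $\partial_x\int\zeta^\xi\Psi\,dy=\int\zeta^\xi\psi_x\,dy-\xi'\mc T(\xi)$. This yields
\begin{equation}\label{Rgraph}
\mc R(\zeta^\xi)=\int(g-a\xi')\,\mc T(\xi)\,dx.
\end{equation}
The $U_j$ are nonnegative, have disjoint supports, and have integrals comparable to one. Also, $-hG_x\simeq h^{-2}$ between different supports. So the same identity gives
\[
\mc R(\zeta^U)=-\sum_ja_j\int U_j'\,\mc T(U)=-\tfrac12\sum_{j\ne k}(a_j-a_k)\iint G_x\,\zeta^{U_j}\zeta^{U_k}\ge\kappa\Pi.
\]

Let $\Xi(\xi)$ be the gradient of $\xi\mapsto\mc R(\zeta^\xi)$. Differentiating \eqref{Rgraph} gives
\[
\Xi(U)=w\mc T(U)+\sum_j(a-a_j)\mc T'(U)U_j'=O(w\tau).
\]
By \eqref{tails}, the term linear in $r$ is therefore $o(\mc N/\eps)$.

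By \eqref{poly}, $\mc R$ is a quadratic polynomial in $\zeta$. Its quadratic part is $-\iint\mathsf k\,\zeta\zeta$, where
\[
2\mathsf k=(w(x)+w(x'))G+\jp aG_x+g(x)G_y+g(x')G_{y'}.
\]
The singular parts of $G_y$ and $G_{y'}$ are opposite, so they appear with the factor $\jp g$. Thus on our graphs, after freezing the weight,
\[
|\mathsf k|\lesssim w\,\omega\br h^{-2}+\eps(w(x)+w(x'))\br h^{-2}.
\]
We have $\Xi'(\xi)f=\mc Wf+2\int\mathsf k\jp f\,dx'$, where $\mc W$ is the derivative of $\Xi$ when a constant is added to $\xi$. To compute $\mc W$, we write, again with the weight frozen,
\[
\Xi(\xi)=w\bigl(\eps\xi-\tfrac12\mathsf f(\xi)\bigr)+2w\int\!\!\int_{1+\xi(x')}^{1+\xi(x)}G_2\,dy'\,dx'+W_\xi g+\int G_\xi\jp g\,dx'.
\]
Adding a constant to $\xi$ changes only the image part of each kernel, whose derivatives are $O(\br h^{-2})$. So for $\xi=U+\theta r$, \eqref{slow} gives
\[
\mc W=w\bigl(\eps-\tfrac12\mathsf f'(\xi)\bigr)-\tfrac12\mathsf f''(\xi)g+o(\eps)w=w(\eps-U)-g+o(\eps)w.
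\]
In the last step we used that $\xi<0$ forces $U=o(\eps)$, and hence $g=o(\eps)w$. The bound on $\mathsf k$ gives $\iint|\mathsf k|\jp r^2\lesssim\mc N$. Taylor's formula now proves \eqref{R} with $\zeta^\eta$ in place of $\zeta$.

The same bounds give $\|\Xi(\eta)\|_{1/w}\lesssim\sqrt{\mc N}$. As a function on the half-plane, the gradient of $\mc R$ at $\zeta^\eta$ is
\[
w\phi+g\phi'-\textstyle\int G(z;x',1)g(x')\,dx'-2\mathsf k\zeta^\eta.
\]
It is Lipschitz in $y$, with constant $O(w)$. Also, $|\iint\mathsf k\,\vr\vr|\lesssim\|\nu\|_w^2$. Hence $\mc R(\zeta)-\mc R(\zeta^\eta)=O(\mc N)$, which completes the proof of \eqref{R}.

\emph{Step 5: Coercivity.} Put $\tilde r=\sqrt wr$ and $\tilde v=\sqrt wv$. The commutators of $\sqrt w$ with $K$ and $M_1$ have norm $o_R(1)$ from $L^2_w$ to $L^2$. Thus \eqref{Gsplit}--\eqref{R} give
\[
\mc G_a\ge\tfrac12\|\nu\|_w^2+\tfrac12\br{\tilde v,M_1(\tilde r+\tilde v)-\eps\tilde r}+\tfrac\eps4\int\bigl(\eps-U-\tfrac gw\bigr)\tilde r^2+\kappa\eps\Pi-o(\mc N).
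\]
On the other hand, \eqref{Teta}, \eqref{Tprime}, \eqref{tails}, and Lemma~\ref{L:collapse} give
\begin{equation}\label{rel2}
M\tilde r=K\tilde v+(U-\eps)\tilde r+o(\sqrt{\mc N})\quad\text{in }L^2.
\end{equation}
We now repeat the algebra that led from \eqref{rel} to \eqref{comp}, with $F=(U-\eps)\tilde r$ and $f=J\tilde r$. It shows that $(|D|+\eps-U)f=B\tilde v+o(\sqrt{\mc N})$ and
\[
\mc G_a\ge\mc Q(f)+\tfrac12\bigl(\|\nu\|_w^2-\|B\tilde v\|^2\bigr)+\kappa\eps\Pi-o(\mc N).
\]
Here $\mc Q$ is the form in Corollary~\ref{C:Hess}, rescaled to length $1/\eps$, with $A=U/2\eps$ and $A_1=g/2\eps w$.

The condition $\Theta_{x_j}'(0)=0$ says that $r+\int\vr\,dy$ is orthogonal to $\varphi'(\eps(x-x_j))$. So the sum in Corollary~\ref{C:Hess} contributes only $o(\mc N)$. We obtain
\[
\mc Q(f)\ge\kappa\bigl(\|B\tilde v\|^2+\eps^2\|\tilde r\|^2\bigr)-o(\mc N).
\]
Finally, \eqref{rel2} controls $\|M\tilde r\|$, and the proposition follows.
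\end{proof}

\subsection{General states}

\begin{proof}[Proof of Theorem~\ref{T:mono}]
Fix $\mu$ as in Proposition~\ref{P:tame}. Then take $\theta$ from Proposition~\ref{P:wild}, applied with $\mu/2$, and finally fix $\eps_0$. We claim that if $R$ is large, depending on $\beta$, then for each state there are finitely many disjoint intervals $I_k$, with centers $s_k$ and lengths at most $R$, such that $\zeta^0=\zeta1_{\{x\notin\bigcup I_k\}}$ is $\mu$-tame, its marked points are marked points of $\zeta$, and
\begin{equation}\label{decomp}
\mc G_a(\zeta)\ge\mc G_a(\zeta^0)+\tfrac12\theta\eps^3\sum_kw(s_k).
\end{equation}

It suffices to prove this along a subsequence of any sequence $(\zeta_n,c_n,R_n)$ with $R_n\to\infty$. Fix a small $\kappa_1=\kappa_1(\beta,\mu)$. By concentration compactness for the measures $p_n\,dx$, there are finitely many mutually diverging centers $s_k=s_{k,n}$ such that unit intervals diverging from all of them eventually carry impulse at most $\kappa_1$. Let $I_k$ be centered at $s_k$, with length tending to infinity so slowly that the recentered restriction of $p_n\,dx$ to the double of $I_k$ is tight. We keep only those $k$ for which $\zeta_n1_{I_k}$ is not $\frac\mu2$-tame.

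By \eqref{G}, Lemma~\ref{L:thick}, and \eqref{poly}, the quantities in the definition of tameness change little when we remove vorticity that is distant or has small impulse. So $\zeta_n^0$ is $\mu$-tame near each discarded center. Elsewhere it is $\mu$-tame with $\eta_*=0$, because $\kappa_1$ is small. By tightness, marked points in the double of $I_k$ stay at bounded distance from $s_k$. Thus the marked points of $\zeta_n$ are divided among $\zeta_n^0$ and the $\zeta_n1_{I_k}$, with the same values of $\chi_j$.

Once the marked points and the functions $\Theta_{x_j}$ are given, \eqref{poly} and \eqref{Pdot0} exhibit $\mc G_a$ as a sum of multilinear forms in $\zeta$, of degree at most three. Consider a term in which one argument, or the marked point, lies in $I_k$. By \eqref{G}, \eqref{W}, and \eqref{ue}, its kernel is bounded away from the diagonal by $C_\beta w(s_k)$, times one power of $\br y$ for each argument, times factors that decay in the horizontal separations. Separations between integration variables contribute $\br h^{-3/4}$, which is square integrable. Moreover, $\int\br y|\zeta|\,dy$ is bounded in $L^2+L^1$, and the number of marked points is bounded. So if $I_k$ grows slowly enough, the region where some separation exceeds $\sqrt{R_n}$ contributes $o(w(s_k))$.

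In the remaining region, we may replace $a$ by its tangent line at $s_k$. This produces $w(s_k)$ times the corresponding term of $\mc G_x$. By Lemma~\ref{L:thick}, such a term is small when one argument has small impulse. Tightness therefore shows that the terms coupling $I_k$ to its complement tend to zero. Hence
\[
\mc G_a(\zeta_n)=\mc G_a(\zeta_n^0)+\sum_kw(s_k)\bigl[\mc G_x(\zeta_n1_{I_k})+o(1)\bigr],
\]
and Proposition~\ref{P:wild} gives \eqref{decomp}.

Now fix such an $R$. Part (i) follows from \eqref{decomp} and Proposition~\ref{P:tame}. In (ii), the intervals $I_k$ must escape to infinity, and $\mc N(\zeta_n^0)\to0$. So $\nu$ and $r$ tend to zero locally in $L^2$. Since $\Pi\to0$, at most one marked point stays bounded, and for that point $d_j\to\infty$. This proves (ii).

For (iii), either some $I_k$ meets $[-1,1]$, in which case $\mc G_a\gtrsim_\beta1$, or $\zeta=\zeta^0$ over this interval. In the latter case, we use $p\lesssim\nu^2+r^2+U^2$ for $\zeta^0$.
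\end{proof}

\section{Soliton resolution}\label{S:res}

We first rule out speeds that are not covered by Theorem~\ref{T:mono}.

\begin{lemma}\label{L:fast}
If $P\le\delta$ and $\delta\ll\eps_0$ is small enough, then $\int_{x>ct}p(t,x)\,dx\to0$ for every $c>1+\frac12\eps_0$.
\end{lemma}

\begin{proof}
We use \eqref{Pdot0} in the frame of speed $1+\frac12\eps_0$. Fix $\vk\ll\eps_0$, and write $p=p_1+p_2$ according to whether $|y-1|\le\vk$ or not. For small $\delta$, the first term in \eqref{Pdot0} is at most $-(1+\frac14\eps_0)\int wp_1-\kappa\int wp_2$.

The part of $\zeta$ in $|y-1|\le\vk$ satisfies $|\int\zeta\,dy|^2\le2p_1$. Also, $\int|hG_x|\,dx'=1$ at $y=y'=1$. Freezing the weight and using Lemma~\ref{L:thick}, we see that the second term in \eqref{Pdot0} is at most
\[
\bigl(1+O(\vk^{1-})+o_R(1)\bigr)\int wp_1+O(\sqrt\delta/\vk)\int wp_2.
\]
So $\dot P_a\le0$ for $a$ and all its translates. Translating $a$ far to the right makes $P_a(0)$ arbitrarily small.
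\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:Euler}]
Fix $\beta\in(0,\frac12\eps_0)$ and take $R$ from Theorem~\ref{T:mono}. For $c\in I:=[1+\beta,1+\eps_0]$, let $\Sigma(t,c)$ and $\mc G(t,c)$ be the values of $\Sigma$ and $\mc G_a$, with speed $c$, at the state $\zeta(t,\cdot+ct)$. Then $\Sigma(t,c)$ decreases to a limit $\Sigma_\infty(c)$, and $\int_0^\infty\!\int_I\mc G\,dc\,dt<\infty$.

Call a sequence $t_n\to\infty$ \emph{good} if $t_n\int_I\mc G(t_n,c)\,dc\to0$. For every $t_n\to\infty$, there is a good sequence $t_n'$ with $t_n'/t_n\to1$.

\emph{Step 1: Good sequences.} Let $t_n$ be good. This means that $\int_{t_nI}\mc G(t_n,x/t_n)\,dx\to0$. If $s_n\in t_nI$ and $s_n/t_n\to c$, then Theorem~\ref{T:mono}(ii) shows that every weak limit of $\zeta(t_n,\cdot+s_n)$ is $0$ or a translate of $\zeta_c$. Each nonzero limit has impulse $\gtrsim\beta$. So after passing to a subsequence, we may list them all. They have finitely many mutually diverging centers $s_{j,n}$, with $s_{j,n}/t_n\to c_j$.

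By Lemma~\ref{L:fast} and the completeness of this list, every marked point in $x\ge(1+\beta)t_n$, for any speed in $I$, lies at bounded distance from one of the $s_{j,n}$. We now integrate Theorem~\ref{T:mono}(iii) over the position $ct_n$. For $c>1+\beta$, this shows that the impulse in $x>ct_n$ at distance at least $L$ from these centers is $O(L^{-3})+o(1)$. Weak convergence of $q\in[0,1]$ to an indicator function implies convergence in $L^1_{\mathrm{loc}}$. Thus \eqref{res} holds along our subsequence, for all $c>1+\beta$ distinct from the $c_j$.

\emph{Step 2: The speeds.} Along this subsequence, if $c_n\to c>1+\beta$, then
\begin{equation}\label{limit}
\Sigma(t_n,c_n)\to a(\infty)\sum_{c_j>c}\bigl(e(c)-e(c_j)\bigr)P(\zeta_{c_j}).
\end{equation}
Indeed, $S-\lambda P=e(c)P-E$, and marked points that diverge from the ray contribute $O(w_j)\to0$. A wave of speed $c$ contributes nothing. If it diverges from the ray, this is because $\mc F_1(\zeta_c)=0$. If it does not, its contribution to $\mc F_a$ is canceled by $\mc C_j$.

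The right side of \eqref{limit} must equal $\Sigma_\infty(c)$. It is a piecewise linear function of $e(c)$, whose corners determine the speeds $c_j>1+\beta$ and their multiplicities. So these do not depend on the good sequence. Moreover, \eqref{limit} and monotonicity in $t$ show that $\Sigma(t,\cdot)\to\Sigma_\infty$ locally uniformly on $(1+\beta,1+\eps_0]$.

\emph{Step 3: Arbitrary sequences.} Let $t_n\to\infty$ be arbitrary, and let $c_n=s_n/t_n\to c\in(1+\beta,1+\eps_0)$. By the uniform convergence,
\[
\int_{t_n}^\infty\mc G(t,c_n)\,dt=\Sigma(t_n,c_n)-\Sigma_\infty(c_n)\to0.
\]
So $\mc G(t_n',c_n)\to0$ for some $t_n'=t_n+o(1)$. The solution is uniformly weakly continuous in time. Therefore every weak limit of $\zeta(t_n,\cdot+s_n)$ is $0$ or a translate of $\zeta_c$.

\emph{Step 4: Conclusion.} Let $\mathfrak p_t$ be the image of $p(t,x)\,dx$ under $x\mapsto x/t$. By \eqref{Pdot0}, $\frac d{dt}\int\alpha\,d\mathfrak p_t=O(1/t)$ for every test function $\alpha$. Comparing with good sequences, we deduce that
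\begin{equation}\label{measure}
\mathfrak p_t\rightharpoonup\sum_jP(\zeta_{c_j})\,\delta_{c_j}\quad\text{on }(1+\beta,\infty)\text{ as }t\to\infty.
\end{equation}

Let $c$ be one of these speeds, with multiplicity $m$. Consider the points marked for speed $c$ in a narrow cone about $x=ct$. By \eqref{measure}, they satisfy $x_j/t\to c$. By Step 3, the solution converges weakly to $\zeta_c$ around each of them, and they diverge from one another. So for large $t$ they move continuously and their number is constant. By Step 1, this number is $m$.

These $m$ waves account for all the impulse that \eqref{measure} assigns to the cone. Together with Lemma~\ref{L:fast}, this proves \eqref{res} for $c>1+\beta$. Since $\beta$ was arbitrary, \eqref{res} holds for all $c>1$ distinct from the $c_j$. The convergence of the velocity follows from Lemma~\ref{L:thick} and \eqref{G}, applied with a slightly smaller $c$.

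The first inequality in \eqref{sums} follows from \eqref{measure}. For the second, translate the solution far to the right. This does not change the speeds, while $\Sigma(0,c)$ tends to $a(\infty)[e(c)P-E]$. By monotonicity and \eqref{limit},
\[
\sum_{c_j>c}\bigl[e(c)P(\zeta_{c_j})-E(\zeta_{c_j})\bigr]\le e(c)P(\zeta)-E(\zeta).
\]
It remains to let $c\downarrow1$, so that $e(c)\to1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:stab}]
If $E>P$, then \eqref{sums} forces $N\ge1$ and gives
\[
E-P\le\sum_j(e(c_j)-1)P(\zeta_{c_j})\le(e(c_1)-1)P.
\]
Thus $e(c_1)\ge E/P$, while $P(\zeta_{c_1})\le P$. If the data converge to $\zeta_c$, then $P\to P(\zeta_c)$ and $E/P\to e(c)>1$. Both $e$ and $c\mapsto P(\zeta_c)$ are strictly increasing, so $c_1\to c$. The first inequality in \eqref{sums} then bounds the impulse of the remaining waves.
\end{proof}

\end{document}
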